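\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{defin}{Definition}[section]

\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dl}{d_{\mathrm{lg}}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}

\def\proof{\smallskip\noindent{\it Proof.} }
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}\medskip}

\title{No Szemer\'edi lemma and no blow-ups\\ for regular graphs of large
girth\footnote{AMS Subject Classification: Primary 05C80,
Secondary 37A20, 14G35}}
\author{Claude}
\date{Autonomous unpublished manuscript}

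\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 3$ we construct $d$-regular expanders of arbitrarily large
girth that stay at a fixed local-global distance from all random block models,
even those with a small linear number of blocks, and from all graphs with
twice as many vertices. Both facts come from a universality theorem: any
sequence of bounded degree graphs can be encoded, at linear size, in the
local-global statistics of regular graphs of large girth.
\end{abstract}

\section{Introduction}

We begin with the metric. All graphs are finite and of bounded degree, and
$|G|$ is the number of vertices of $G$. A coloring of $V(G)$ with $k$ colors
determines a probability distribution, the law of the colored $r$-ball around
a uniform random vertex. Let $Q_{r,k}(G)$ be the set of distributions obtained
from all such colorings. The {\bf local-global distance} is
$$\dl(G,H)=\sum_{r,k\geq 1}2^{-r-k}\,
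\mathrm{dist}\big(Q_{r,k}(G),Q_{r,k}(H)\big),$$
where dist is the Hausdorff distance with respect to total variation. It is
due to Bollob\'as and Riordan \cite{BR}, and its limit objects were
constructed by Hatami, Lov\'asz and Szegedy \cite{HLS}. The terms with $k=1$
give Benjamini--Schramm convergence. The other terms control cuts, independent
sets and the like, as the cut distance does for dense graphs.

\begin{defin}
A {\bf block model} with $N$ vertices and $t$ classes is the following random
multigraph. Each vertex has at most $d$ half-edges. The half-edges are divided
into $t$ classes, and each class is paired with a class of the same size, or
with itself if its size is even. The half-edges of paired classes are joined
by independent uniform perfect matchings.
\end{defin}
For $t=1$ this is the configuration model. A random $M$-fold lift of an
arbitrary graph has $t\leq dN/M$. If we partition a graph into $k$ parts and
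rewire it at random, keeping the degree of each vertex into each part, we get
a block model with $t\leq k^2$.

Szemer\'edi's lemma implies that a dense graph is close in cut distance to a
random graph built on a bounded partition. In particular, it is close to
graphs of every large order. For bounded degree graphs, Elek and Lippner, and
independently Angel and Szegedy, found a decomposition into boundedly many
quasihomogeneous pieces (see \cite{EL}). This leaves open whether the pieces
resemble random graphs. The general problem of finding random models that
match the metrics for sparse graphs was raised in \cite{BR}.

Short cycles are an obvious obstruction, so the question is really about
graphs of large girth. For these, half of a regularity lemma is true. If one
classifies half-edges by their colored neighborhoods and rewires, the
statistics of any fixed number of colorings are nearly preserved. This is how
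Bowen \cite{Bow} and Elek \cite{E} approximate unimodular trees. The missing
half is to do this without creating new statistics. We show that this is
impossible.

\begin{theorem}\label{main}
For every $d\geq 3$ and $L\geq 2$ there are constants $\ep,c,C>0$ and a
sequence $(G_n)$ of $d$-regular expanders with girth tending to infinity such
that the following hold for all $n$.
\begin{enumerate}
\item If $H$ is any block model with $N$ vertices and $t$ classes, then
$$\mathbb{P}\big(\dl(H,G_n)<\ep\big)\leq (Ct/N)^{cN}.$$
\item If $H$ is any graph with degrees at most $d$ and
$2|G_n|\leq|H|\leq L|G_n|$, then $\dl(H,G_n)\geq\ep$.
\end{enumerate}
\end{theorem}

Expanders cannot be cut further in the sense of \cite{EL}. Yet by the first
statement no partition of $G_n$ into $o(|G_n|^{1/2})$ parts is regular, and
$G_n$ is far from a typical $M$-fold lift of any graph once $M$ exceeds a
constant. The second statement rules out models of every other kind that come
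in all sizes. Indeed, take $L=4$ and a subsequential limit of $(G_n)$. It is
an acyclic $d$-regular graphing that is a local-global limit of finite graphs,
but not of any sequence with $|H_{j+1}|/|H_j|\to 1$.

Behind Theorem \ref{main} is a more general fact. We allow {\bf labels} on
vertices and half-edges, taken from a fixed finite set and regarded as part of
the balls. For sequences $\G=(G_n)$ and $\bH=(H_n)$ we write $\G\sim\bH$ if
$\dl(G_n,H_n)\to0$.

\begin{defin}
$\G$ {\bf encodes} $\X$ if the following holds along every subsequence of the
indices. For each $\bH\sim\G$ there is an $\X'\sim\X$ with
$$\frac{|X'_n|}{|X_n|}=(1+o(1))\frac{|H_n|}{|G_n|}.$$
\end{defin}

\begin{theorem}\label{enc}
Let $d\geq3$, and let $\X$ be any sequence of simple, possibly labeled graphs
of bounded degree with $|X_n|\to\infty$. Then $\X$ is encoded by a sequence
$\G$ of unlabeled $d$-regular expanders with girth tending to infinity and
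$|G_n|=\Theta(|X_n|)$.
\end{theorem}

Thus the colorings of a graph that is locally a tree can force an arbitrary
pattern of short cycles to exist in another graph of proportional size. To
achieve this, we split each vertex of $X_n$ into distant copies and use an
error correcting code to force the copies to carry the same color.

For graphs with many short cycles, strong rigidity phenomena are known. They
include the failure of the Aldous--Lyons conjecture \cite{BCLV} and the work
of Kun and Thom \cite{KT} on almost automorphisms. Closest to our second
statement is the paper of Alekseev and Thom \cite{AT}, who used \cite{KT} and
\cite{BC} to recover the size of a set from approximate actions of Kazhdan
groups on it. Our Size Lemma is a version of their argument. These results
read relations from short cycles, and Theorem \ref{enc} removes the need for
such cycles.

The codes we use are Tanner codes \cite{Ta}. Evaluating modular forms at
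supersingular points goes back to \cite{TVZ}, and Dinur, Evra, Livne, Lubotzky
and Mozes \cite{DELLM} proposed Shimura surfaces, of a different kind, as a
tool for locally defined codes.

Section \ref{back} collects the background and the results we quote.
Section \ref{three} contains three lemmas, from which Theorem \ref{main} is
derived in Section \ref{mainsec} with the help of Theorem \ref{enc}. The
latter is proved in Section \ref{encsec}.

\section{Colorings, codes and surfaces}\label{back}
\subsection{Transferring colorings}

We usually drop the index $n$. {\bf Almost all} means all but $o(N)$, where
$N$ is the order of the graph in question. Changing $o(N)$ vertices and edges
gives an equivalent sequence. Encoding is a transitive relation.

Suppose that $\G\sim\bH$, and color the graphs $G_n$ with a fixed finite set
of colors. By a diagonal argument there are colorings of the $H_n$ with
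asymptotically the same distribution of $r$-balls for every $r$. We say that
the colorings are {\bf transferred} to $\bH$. Transfer works in both
directions, and it preserves local conditions that hold at almost all
vertices. In simple graphs it also applies to colorings of half-edges, which
can be recorded at the vertices. If an $o(N)$ estimate holds for every
sequence of colorings, then it holds uniformly, since we may take the worst
coloring for each $n$.

\subsection{Coded graphs}

Fix
$$p=43,\qquad D=p^2+1=1850,\qquad a=2p-1=85.$$
Let $\F$ be a finite field of characteristic $p$, to be chosen in the Code
Lemma, and put $q=|\F|$. A {\bf coded graph} is a multigraph $Y$ in which
every half-edge $h$ carries a linear form $\ell_h$ on $\F^a$. A function
$f:V(Y)\to\F^a$ {\bf satisfies} the edge with half-edges $h$ at $u$ and $h'$
at $v$ if
$$\ell_h(f(u))=\ell_{h'}(f(v)).$$
The functions satisfying all edges are the {\bf codewords}. They form a vector
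space $\Co(Y)$.

A vertex is {\bf full} if it has $D$ half-edges and any $a$ of their forms are
linearly independent. At a full vertex, a nonzero vector is annihilated by
fewer than $a$ of the forms.

\begin{defin}
A multigraph $H$ is {\bf $\alpha$-rich} if some minor of $H$ can be made into
a coded graph in which the codewords supported on full vertices form a space
of dimension at least $\alpha|H|$.
\end{defin}

\subsection{Shimura surfaces}

\begin{propo}\label{shimura}
There are smooth connected projective surfaces $M_m$ over $\overline{\F}_p$,
finite \'etale maps $M_{m+1}\to M_m$ of bounded degree, and a reduced curve
$Z_0\subset M_0$ with preimages $Z_m\subset M_m$, such that:
\begin{enumerate}
\item $\chi(\mathcal{O}_{M_0})>0$.
\item The components of $Z_m$ are projective lines of self-intersection $-2p$.
They cross transversally, two at each crossing point, and each contains
$p^2+1$ crossing points.
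\item The girth of the dual graph of $Z_m$ tends to infinity.
\end{enumerate}
\end{propo}

This is the known description of the supersingular locus of a quaternionic
Hilbert--Blumenthal surface at an inert prime. Take the quaternion algebra
over $\Q$ ramified at $11$ and $19$, and extend scalars to $\Q(\sqrt5)$. In
this field $11$ and $19$ split and $43$ is inert, so we get a totally
indefinite division algebra that is split at $p$. The associated surfaces of
level $3^{m_0+m}$, with $m_0$ large, have smooth projective models over
$\Z_{(p)}$ with \'etale transition maps (\cite[\S\S1--2]{KR},
\cite[\S5]{Ko}). Let the $M_m$ be compatible components of the geometric
special fibers that contain supersingular points, and let $Z_m$ be the
supersingular locus.

The surface $M_0$ is the reduction of a compact quotient of a product of two
half-planes, so $\chi(\mathcal{O}_{M_0})=c_2/4>0$. The configuration of lines
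is described in \cite{St} and \cite[\S4]{KR}. For the self-intersection see
\cite{BG} and \cite{TX}. By \cite[\S4]{KR}, the dual graph is a union of
quotients of the Bruhat--Tits tree of $\mathrm{PGL}_2(\Q_{p^2})$ by the
congruence subgroups of level $3^{m_0+m}$ in finitely many cocompact lattices.
These subgroups are normal and nested, with trivial intersection, which gives
the third statement.

\subsection{Groups and random graphs}

We write $d_H$ for the normalized Hamming distance between permutations.

\begin{propo}[Becker, Chapman \cite{BC}]\label{bc}
There is an absolute constant $C$ with the following property. Let $Q$ be a
finite group, and let $\sigma_g$ $(g\in Q)$ be permutations of a finite set
$V$ with $d_H(\sigma_{gh},\sigma_g\sigma_h)\leq\delta$ for all $g,h$. Then $Q$
acts on a set $V^+\supset V$ with $|V^+|\leq(1+C\delta)|V|$ so that each $g$
agrees with $\sigma_g$ at all but $C\delta|V|$ points of $V$.
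\end{propo}

\begin{propo}\label{sl}
Let $r\geq5$ be a prime. The group $\Gamma=\SL_r(\F_r[x])$ is finitely
presented and has property (T). The order of each of its finite quotients lies
in $[\frac34r^j,r^j]$ for some integer $j$.
\end{propo}
\proof
For the first sentence see \cite{RS} and \cite{BHV}. By \cite{Ba} and
\cite{BMS}, every finite quotient is a quotient of some $\SL_r(\F_r[x]/(f))$
by a group of scalars. The scalars satisfy $z^r=1$, so they form an $r$-group.
Hence the order is a power of $r$ times
$\prod_{\mathfrak p\mid f}\prod_{i=2}^r(1-r^{-i\deg\mathfrak p})$. By the
Euler product for $\F_r[x]$, this factor is at least
$\prod_{i\geq2}(1-r^{1-i})\geq\frac34$. \qed

The last fact holds for random regular graphs of any fixed girth
(\cite[\S4.6]{HLW}, \cite[\S2.4]{Bo}), and follows by a diagonal argument.

\begin{propo}\label{rrg}
Given $d\geq3$ and $\eta>0$, there are $h,\gamma>0$ and $d$-regular graphs of
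every large even order $N$, with girth tending to infinity, such that every
set $A$ with $|A|\leq N/2$ is left by at least $h|A|$ edges, and every set $A$
with $|A|\leq\gamma N$ spans at most $(1+\eta)|A|$ edges.
\end{propo}

\section{The Three Lemmas}\label{three}

The Code Lemma produces rich graphs of large girth. The Counting Lemma shows
that block models are not rich. The Size Lemma produces graphs, with short
cycles, whose statistics restrict their order.

\subsection{The Code Lemma}

A coded graph with full vertices has $85$ unknowns and $925$ equations per
vertex. Nevertheless it can have many codewords.

\begin{lemma}[The Code Lemma]
For a suitable $\F$ there are $c_0>0$ and coded graphs $Y_m$, all of whose
vertices are full, such that the girth of $Y_m$ tends to infinity,
$|Y_{m+1}|/|Y_m|$ is bounded, and for large $m$:
\begin{enumerate}
\item $\dim\Co(Y_m)\geq c_0|Y_m|$;
\item every set $A$ of at most $|Y_m|/2$ vertices is left by at least
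$(a+1)|A|$ edges.
\end{enumerate}
\end{lemma}
\proof
Let $Y_m$ be the dual graph of $Z_m$, and let $K$ denote the canonical bundle.
By adjunction $K$ has degree $2p-2$ on each line, so its sections on a line
form a space of dimension $a$. On $M_0$, choose a basis of this space for each
line, and a basis of the fiber of $K$ at each crossing point. Evaluation at
the crossing points then gives forms $\ell_h$, and any $a$ of those on one
line are independent. Let $\F$ be a finite field containing their
coefficients.

Since $M_m\to M_0$ is \'etale, $K$ pulls back to $K$, and each line of $Z_m$
maps isomorphically to a line of $Z_0$. Pulling back the bases makes $Y_m$ a
coded graph over $\F$ with full vertices.

Restriction to $Z_m$ maps $H^0(M_m,K)$ into $\Co(Y_m)\otimes\overline{\F}_p$,
with kernel $H^0(M_m,K-Z_m)$. For each line $E$ we have
$Z_m\cdot E=(p-1)^2>0$, so $Z_m$ is nef. Also
$$(K-Z_m)\cdot Z_m=\big(2p-2-(p-1)^2\big)|Y_m|<0.$$
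Hence the kernel is zero. By Serre duality and the multiplicativity of $\chi$
in \'etale covers,
$$\dim\Co(Y_m)\geq h^0(M_m,K)\geq\chi(\mathcal{O}_{M_m})-1
=\frac{|Y_m|}{|Y_0|}\chi(\mathcal{O}_{M_0})-1.$$

The intersection matrix of the lines is the adjacency matrix of $Y_m$ minus
$2p$ times the identity. By the Hodge index theorem it has at most one
positive eigenvalue. So the second adjacency eigenvalue is at most $2p$, and
$A$ is left by at least $(D-2p)|A|/2\geq(a+1)|A|$ edges. \qed

\subsection{The Counting Lemma}

The proof below is a first moment argument of the kind that gives the entropy
inequalities in \cite{BSz}.

\begin{lemma}[The Counting Lemma]
For every $\alpha>0$ there is a $C=C(\alpha,d,q)$ such that a block model with
$N$ vertices and $t$ classes is $\alpha$-rich with probability at most
$(Ct/N)^{\alpha N/2}$.
\end{lemma}
\proof
We may assume $t\leq N$. Suppose that an outcome $H$ is $\alpha$-rich. Call
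the connected sets contracted to the vertices of the minor {\it nodes}. Each
edge $e$ of the minor defines a linear functional $\varphi_e$ on codewords,
the common value of its two forms.

Put $b=\lceil d/\alpha\rceil$. Start with the space of codewords supported on
full nodes. As long as more than $b$ edges define the same nonzero functional
on the current space, pass to its kernel. An edge is used in this way at most
once, so there are at most $dN/2b$ steps. We end with a space $\Co_0$ of
dimension at least $\alpha N/2$.

Let $S$ be the set of nodes, and $R$ the set of edges, on which $\Co_0$ does
not vanish identically. Edges of $R$ have both ends in $S$, and
\begin{equation}\label{RS}
|R|\geq\tfrac12(D-a)|S|\geq 2a|S|\geq 2\dim\Co_0\geq\alpha N.
\end{equation}

Choose $m\geq0$ with $N/t\leq q^m\leq qN/t$. Take independent uniform
$f_1,\dots,f_m\in\Co_0$, and call $(\varphi_e(f_j))_{j\leq m}$ the {\it name}
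of $e\in R$. Let $r_e$ be the number of edges of $R$ that join the same two
classes as $e$. Let $s_e$ be the number of these that have the same name as
$e$. Distinct functionals give the same name with probability $q^{-m}$, so
$\mathbb{E}s_e\leq b+r_et/N$. As $\sum_{e\in R}1/r_e\leq t$, we can fix the
$f_j$ so that
\begin{equation}\label{names}
\sum_{e\in R}s_e/r_e\leq(b+d)t.
\end{equation}

We now bound the probability that such data exist. First specify the
half-edges of spanning trees of the nodes, the half-edges of $R$, and the
forms on the latter. There are at most $C_1^N$ choices. Condition on the
half-edges of $R$ being matched among themselves, and on all other edges of
$H$. This determines the nodes of $S$, and $R$ is still a uniform matching
within each pair of classes. Next specify the values of $f_1,\dots,f_m$ on
$S$. By (\ref{RS}) the number of choices is
$$q^{am|S|}\leq(qN/t)^{|R|/2}.$$

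Every half-edge of $R$ now has a name, and the matching must join equal names.
Suppose that a pair of classes carries $r$ edges, of which $s_z$ must have
name $z$. The probability that its matching respects the names is
$\prod_zs_z!/r!$ if the two classes differ, and
$\prod_z(2s_z-1)!!/(2r-1)!!$ if they coincide. Both are at most
$\prod_z(6s_z/r)^{s_z}$. By (\ref{RS}), (\ref{names}) and the inequality of
arithmetic and geometric means, the total probability is at most
$$\prod_{e\in R}\frac{6s_e}{r_e}\leq\Big(\frac{6(b+d)t}{|R|}\Big)^{|R|}
\leq(C_2t/N)^{|R|}.$$
If $qC_2^2t\leq N$, the union bound gives $C_1^N(qC_2^2t/N)^{\alpha N/2}$.
Otherwise the lemma is trivial for $C\geq qC_2^2$. \qed

\subsection{The Size Lemma}

Let $\Gamma$ be a finitely presented group with property (T), and let $\Sigma$
be a finite symmetric generating set. A finite quotient of $\Gamma$ carries
the permutations $\lambda_s(x)=sx$ and $\rho_s(x)=xs^{-1}$ for $s\in\Sigma$.
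We regard it as a simple labeled graph, its {\bf two-sided Cayley graph}. The
labels say which of these permutations fix a vertex or move it along a given
edge.

\begin{lemma}[The Size Lemma]
Let $\X$ be a sequence of two-sided Cayley graphs of finite quotients of
$\Gamma$, and let $\X'\sim\X$. Then $|X'_n|$ is $1+o(1)$ times the order of a
finite quotient of $\Gamma$.
\end{lemma}
\proof
We follow the method of \cite{KT} and \cite{AT}. Put $V=V(X')$ and $N=|V|$.
After $o(N)$ changes, the labels define permutations $\lambda_s,\rho_s$ of
$V$. At almost all points each family satisfies the defining relations of
$\Gamma$, and the two families commute. The finite quotients of $\Gamma$ are
expanders. Transferring subsets of $V$, we get a $\kappa>0$ such that
\begin{equation}\label{exp}
\sum_s|\lambda_sA\,\triangle\,A|\geq\kappa\min(|A|,N-|A|)-o(N)
\end{equation}
uniformly in $A\subset V$. The same holds for $\rho$.

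For a permutation $\sigma$ of $V$ put
$\df(\sigma)=\sum_sd_H(\sigma\lambda_s,\lambda_s\sigma)$. Apply (\ref{exp}) to
the set where two permutations agree. It shows that two permutations of defect
$o(1)$ are at distance $o(1)$ or $1-o(1)$.

\smallskip\noindent
{\it Claim. There are $\eta_0>0$ and $\delta_n\to0$ such that every $\sigma$
of defect $\eta\leq\eta_0$ is within $O(\eta)+o(1)$ of a permutation of defect
at most $\delta_n$.}

\smallskip
Let the $\lambda_s$ act diagonally on functions on $V\times V$, with the norm
$\|F\|^2=N^{-1}\sum|F|^2$. On matrices with bounded absolute row and column
sums, each relator acts trivially up to $o(1)$ in norm. So the closed span of
such matrices in any ultraproduct is a unitary representation of $\Gamma$.

Let $\xi$ be the indicator of the graph of $\sigma$, so that
$\|\lambda_s\xi-\xi\|^2\leq2\eta$. Let $F$ be obtained from $\xi$ by $j$ steps
of the lazy random walk given by the $\lambda_s$. By property (T) there is a
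$\theta<1$ such that, for each fixed $j$,
$$\|F-\xi\|^2\leq O(\eta)+o(1),\qquad\|\lambda_sF-F\|\leq2\theta^j+o(1).$$
The implied constant does not depend on $j$, and the estimates are uniform in
$\sigma$.

The matrix $F$ is doubly stochastic. So for $\frac12<y<\frac34$ the set
$B_y=\{F>y\}$ is the graph of a partial bijection. It differs from the graph
of $\sigma$ in at most $16N\|F-\xi\|^2$ points. By Cauchy--Schwarz,
$$\int_{1/2}^{3/4}|\lambda_sB_y\,\triangle\,B_y|\,dy
\leq\sqrt2\,N\|\lambda_sF-F\|.$$
Hence some $B_y$ is invariant up to $(O(\theta^j)+o(1))N$ points. For small
$\eta_0$ its domain has at least $N/2$ points, so by (\ref{exp}) it misses
only $(O(\theta^j)+o(1))N$ points. Extend $B_y$ to a permutation and let $j$
tend to infinity slowly. This proves the Claim.

\smallskip
Increase $\delta_n$ so that all $\rho_s$ have defect at most $\delta_n$. Among
permutations of defect at most $\delta_n$, being at distance less than
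$\frac12$ is an equivalence relation, with classes of diameter $o(1)$. By the
Claim, composition makes the classes a finite group. As $\Gamma$ is finitely
presented, the classes of the $\rho_s$ generate a quotient $Q$ of $\Gamma$ for
large $n$. Choose representatives and apply Proposition \ref{bc}. We get an
action of $Q$ on $N+o(N)$ points that is uniformly close to the
representatives. By (\ref{exp}) for $\rho$, it has an orbit $O$ with
$|O|=(1+o(1))N$.

Each $\lambda_s$ commutes with each $g\in Q$ at all but $o(N)$ points,
uniformly in $g$. Average the indicator of the graph of $\lambda_s$ over $Q$,
and keep the points of $O\times O$ where the average exceeds $\frac12$. This
set is the graph of a $Q$-equivariant permutation of $O$ that agrees with
$\lambda_s$ at almost all points. The orbits of the group generated by these
permutations have equal size, so by (\ref{exp}) there is only one. Hence all
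points of $O$ have the same stabilizer in $Q$. This stabilizer is normal, and
$|O|$ is the order of a quotient of $\Gamma$. \qed

\section{The proof of Theorem \ref{main}}\label{mainsec}

In the next section we prove Theorem \ref{enc} with the following addition.
\begin{quote}
(R) There is an $\alpha>0$ such that, whenever $\bH\sim\G$ along a
subsequence, $H_n$ is $\alpha$-rich for all large $n$ in that subsequence.
\end{quote}
Choose a prime $r>2L$. Let $X_n$ be the two-sided Cayley graph of
$\SL_r(\F_r[x]/(x^n))$, and let $\G$ be the sequence given by
Theorem \ref{enc}.

We claim that for some $\ep>0$ and all large $n$, every multigraph $H$ with
degrees at most $d$ and $\dl(H,G_n)<\ep$ is $\alpha$-rich and has
$|H|/|G_n|\notin[2,L]$. If not, counterexamples form a sequence $\bH\sim\G$
along some subsequence. By (R) they are eventually $\alpha$-rich. By
Theorem \ref{enc} and the Size Lemma, $|H_n|/|G_n|$ is $1+o(1)$ times a ratio
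of orders of finite quotients of $\SL_r(\F_r[x])$. By Proposition \ref{sl},
such a ratio is at most $\frac43$ or at least $\frac34r>\frac32L$. This is a
contradiction.

Discard finitely many $G_n$. The second statement of the theorem is then part
of the claim, and the first follows from the Counting Lemma. \qed

\section{The Encoding Theorem}\label{encsec}

We encode $\X$ by labeled graphs $\T$ of large girth, then $\T$ by unlabeled
graphs $\bS$, and finally $\bS$ by regular graphs $\G$.

Fix a group $J=(\Z/2)^s$ whose order $k$ is at least twice the degree bound of
$\X$, and color the edges of each $X_n$ properly by elements of $J$. For
$X=X_n$ let $Y$ be the first graph of the Code Lemma with $c_0|Y|\geq2a|X|$.
Then $|Y|=\Theta(|X|)$. We assume throughout that $n$ is large.

\subsection{A cover without new codewords}

A map $g:E(Y)\to J$ defines a cover $\tilde Y$ with vertex set $V(Y)\times J$,
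in which an edge $e=uv$ lifts to the edges from $(u,i)$ to $(v,i+g_e)$. We
pull back the forms to $\tilde Y$.

\begin{lemma}\label{cover}
One can choose $g$ so that every $f:V(\tilde Y)\to\F^a$ that violates
$b\leq|Y|$ edges is constant on all but at most $kb$ fibers $\{v\}\times J$.
\end{lemma}
\proof
For a nontrivial character $\chi:J\to\{\pm1\}$ put
$f_\chi(v)=\sum_i\chi(i)f(v,i)$. Since $p$ is odd, $f$ is constant on a fiber
exactly when all the $f_\chi$ vanish there. Outside a set $B$ of at most $b$
edges of $Y$ we have
\begin{equation}\label{twist}
\ell_h(f_\chi(u))=\chi(g_e)\,\ell_{h'}(f_\chi(v)).
\end{equation}
Let $A$ be the support of $f_\chi$. An edge leaving $A$ lies in $B$, or else
its form at the end in $A$ annihilates the value of $f_\chi$ there. So at most
$a|A|+b$ edges leave $A$. If $|A|\leq|Y|/2$, the Code Lemma gives $|A|\leq b$.

It remains to exclude $|A|>|Y|/2$. In that case both sides of (\ref{twist})
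are nonzero on at least $\frac14(D-a)|Y|-|B|\geq440|Y|$ edges outside $B$.
Take $g$ uniformly at random, and fix $\chi$ and $B$. Reveal the $g_e$,
$e\notin B$, one at a time, and keep track of the space of solutions of the
equations (\ref{twist}) revealed so far. Call the next edge {\it live} if the
left side of its equation is not identically zero on this space. At a live
edge at least one of the two signs lowers the dimension.

A solution with $|A|>|Y|/2$ requires at least $440|Y|$ live edges, while the
dimension can drop at most $85|Y|$ times. By Hoeffding's inequality this has
probability at most $e^{-80|Y|}$. There are fewer than $k$ characters and at
most $(925e)^{|Y|}\leq e^{8|Y|}$ sets $B$, so a suitable $g$ exists. \qed

\subsection{The graphs $T$}

Write $f^1(v)$ for the first coordinate of $f(v)$. Among the $a|Y|$ coordinate
functionals on $\Co(Y)$, at least $c_0|Y|$ are independent. So, after
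permuting the coordinates of $\F^a$, there is a set $I\subset V(Y)$ with
$|I|\geq2|X|$ such that the functionals $f\mapsto f^1(v)$, $v\in I$, are
independent on $\Co(Y)$.

Let $\pi:V(X)\to I$ be an injection. We call $(\pi(x),i)$ the {\bf port} of
$x$ of type $i$, and write $P_i$ for the set of ports of type $i$. For each
edge $xy$ of $X$ of color $i$, join the ports of type $i$ of $x$ and $y$ by a
new edge, called a {\bf link}. Let $T$ be $\tilde Y$ together with the links.
Its labels record the forms, the ports and their types, and the links. They
also copy the labels of $X$ to the ports and links. Links carry no forms and
play no role in the definition of codewords.

\begin{lemma}\label{ports}
The injections $\pi$ can be chosen with the following properties.
\begin{enumerate}
\item Let $z:\pi(V(X))\to\F$. If the functional $f\mapsto\sum_vz(v)f^1(v)$ on
$\Co(Y)$ is a linear function of the values of $f$ at $o(|Y|)$ vertices, then
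the support of $z$ has size $o(|Y|)$.
\item For each fixed $m$, only $o(|Y|)$ links lie on cycles of length at most
$m$.
\end{enumerate}
\end{lemma}
\proof
Take $\pi$ uniformly at random. Given $\ep>0$, choose $\delta>0$ so small that
at most $2^{\ep|Y|/2}$ functionals can be expressed through the values at
$\delta|Y|$ vertices. Each has at most one expression of the form
$\sum_{v\in I}z(v)f^1(v)$. If the support of this $z$ has at least $\ep|Y|$
elements, it lies in the image of $\pi$ with probability at most
$2^{-\ep|Y|}$. So with probability tending to one, no such support lies in the
image.

Suppose that $Y$ has girth greater than $m$. A cycle of length at most $m$ in
$T$ then alternates between single links and paths in $\tilde Y$, and the ends
of each of these paths project to distinct vertices of $Y$. Fix a starting
port and one of the boundedly many sequences of edge choices, beginning with a
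link. Follow it, revealing $\pi$ only as needed.

Up to an event of probability $o(1)$, the following holds at every stage. A
link leads to a vertex of $X$ whose image has not been revealed, and this
image lands at distance more than $m$ from all earlier images. The next path
therefore ends above a vertex of $Y$ whose preimage has not been revealed.
That preimage, if it exists, is neither equal nor adjacent to an earlier
vertex of $X$. Thus the walk closes up with probability $o(1)$. Markov's
inequality and a diagonal argument over $\ep$ and $m$ finish the proof. \qed

Letting $m$ grow slowly, we delete $o(|Y|)$ links and the corresponding edges
of $X$. So we may assume that the girth of $T$ tends to infinity.

\subsection{Decoding}

\begin{propo}\label{decode}
$\T$ encodes $\X$. Moreover, there is a $c_1>0$ such that if $\T'\sim\T$, then
eventually the codewords of $T'$ supported on full vertices form a space of
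dimension at least $c_1|T'|$.
\end{propo}
\proof
Let $\T'\sim\T$, possibly along a subsequence. After discarding $o(|T'|)$
edges, $T'$ is a coded graph together with a matching of links, each joining
two ports of the same type. Let $P'_i$ be its sets of ports. Each has size
$(|X|/|T|+o(1))|T'|=\Theta(|T'|)$.

Call a sequence of $\F$-valued functions $u$ on the ports {\bf admissible} if
$u=f^1$ at almost all ports, for some $f$ that satisfies almost all edges.
This makes sense in both $\T$ and $\T'$. Admissible functions form a vector
space. They stay admissible under transfer, since we can transfer $f$ along
with $u$.

In $T$, a function is admissible if and only if it is constant on the ports of
$x$ for almost all $x\in V(X)$. One direction is Lemma \ref{cover}. For the
other, pull back a codeword of $Y$ with prescribed values on $I$. By transfer,
$T'$ has the following property.
\begin{quote}
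(A) The joint distribution on $P'_i$ of any fixed number of admissible
functions is asymptotically independent of $i$.
\end{quote}

\noindent
{\it Step 1. The map $\Co(T')\to\F^{P'_0}$ given by $f\mapsto f^1$ has corank
$o(|T'|)$.}

Suppose that along a subsequence the corank is at least $\ep|T'|$. A subspace
of dimension $j$ contains a vector with at least $j$ nonzero entries. So the
image is annihilated by some $z:P'_0\to\F$ with at least $\ep|T'|$ nonzero
entries. Extend $z$ by zero.

The functional $\sum_vz(v)f^1(v)$ is a linear combination of the edge
equations. In other words, there are $y_h\in\F$, opposite on the two halves of
each edge, such that
\begin{equation}\label{dual}
\sum_{h\text{ at }v}y_h\ell_h=z(v)\,e^1
\end{equation}
at every vertex $v$, where $e^1$ is the first coordinate form. Transfer $y$
and $z$ to $T$. We get a function $z$ on $P_0$ with support of linear size,
for which (\ref{dual}) holds at almost all vertices. Apply both sides to the
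pullback of any $f\in\Co(Y)$ and sum over the vertices. The left sides add up
to zero. Hence $\sum_vz(v,0)f^1(v)$ is a fixed linear function of the values
of $f$ at $o(|Y|)$ vertices. This contradicts Lemma \ref{ports}.

Almost all vertices of $T'$ are full, so Step 1 proves the second assertion of
the proposition.

\smallskip\noindent
{\it Step 2. Recovering the vertices.}

By Step 1 there is a linear map $\Lambda$ from $\F^{P'_0}$ to functions on all
ports, such that $\Lambda u$ comes from a codeword and agrees with $u$ on a
fixed set containing almost all of $P'_0$. On that set
$$\Lambda(uu')=\Lambda u\cdot\Lambda u',\qquad\Lambda1=1.$$
By (A) these identities hold at almost all ports, uniformly in $u$ and $u'$.

We argue as in the long code test \cite{BGS}. At a given port $w$, the
difference of the two sides of the first identity is a bilinear form in
$(u,u')$. If this form is nonzero, then it is nonzero for at least a quarter
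of all pairs. Averaging over $u$ and $u'$, we find that for almost all $w$ the
map $u\mapsto\Lambda u(w)$ is a unital algebra homomorphism
$\F^{P'_0}\to\F$. It is therefore evaluation at a point $\tau(w)\in P'_0$.

Let $u$ be the indicator of $P'_0\setminus\tau(P'_i)$. Then $\Lambda u$
vanishes on almost all of $P'_i$, so by (A) $u$ vanishes on almost all of
$P'_0$. Since $|P'_i|=|P'_0|+o(|T'|)$, almost every $x\in P'_0$ has exactly
one $\tau$-preimage of each type. These points $x$ are the vertices of $X'$,
and their preimages are their ports. The edges of $X'$ are the links between
these ports, and the labels are read from the links and the ports of type $0$.
We have $|X'|/|X|=(1+o(1))|T'|/|T|$.

A function on the ports of $T'$ is admissible if and only if it is constant on
the ports of $x$ for almost all $x\in V(X')$. Indeed, such a function $u$
equals $\Lambda(u|_{P'_0})$ almost everywhere. Conversely, if $u$ is
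admissible, then $u-\Lambda(u|_{P'_0})$ is admissible and vanishes on almost
all of $P'_0$. By (A) it vanishes at almost all ports.

\smallskip\noindent
{\it Step 3. $\X'\sim\X$.}

Up to negligible sets, colorings of $X$ and of $X'$ are now the same thing as
tuples of admissible functions on $T$ and on $T'$. Fix $r$ and a coloring
$\phi$ of $X$. Refine it, with boundedly many colors, so that it is injective
on every $(r+1)$-ball and determines the labels and edge colors at each
vertex.

For a word $w$ in the alphabet $J$, let $xw$ be the vertex reached from $x$ by
following the edge colors in $w$, staying put when an edge is missing. Put
$\phi_w(x)=\phi(xw)$, and call $(\phi_w(x))_{|w|\leq r+1}$ the {\it view} of
$x$. The functions $\phi_w$ are determined from $\phi$ by the relations
$\phi_{iw}(x)=\phi_w(xi)$, each of which can be checked at a port of type $i$
and its link. Transferring all the $\phi_w$ gives a coloring $\phi'$ of $X'$
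with asymptotically the same distribution of views, and almost everywhere the
same relation to the labels and edge colors. The same works from $X'$ to $X$.

The number of colors in the view of $x$ equals the size of its $(r+1)$-ball in
$X$, and is at most that size in $X'$. Using both directions, we see that the
average sizes of $(r+1)$-balls in $X$ and $X'$ differ by $o(1)$. Hence $\phi'$
is injective on almost all $(r+1)$-balls. When a coloring is injective on the
$(r+1)$-ball, the view determines the colored $r$-ball. Thus $\phi$ and
$\phi'$ have asymptotically the same statistics. The same argument applies to
colorings of $X'$. \qed

\subsection{Removing the labels}

Replace each vertex of $T$, of degree $j$ say, by a tree on $j-2$ vertices, so
that the graph becomes cubic. Color the new vertices with boundedly many
colors so that vertices at distance at most two have different colors. Let the
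color of a vertex also record, for each neighboring color, whether that edge
belongs to one of the trees, together with the original labels. Now replace
each edge by a path whose length is an odd number, at least $3$, that
identifies the unordered pair of colors at its ends. Call the resulting
unlabeled graph $S$. Its order is even and is $\Theta(|T|)$, and its girth
tends to infinity.

The color of a vertex of degree three is the only color common to the three
pairs around it. So $T$ can be read from $S$ by a rule of bounded radius. If
$\bS'\sim\bS$, this rule applies at almost all vertices of $S'$. It yields a
labeled minor $T'$ of $S'$ with $|T'|/|T|=(1+o(1))|S'|/|S|$. A coloring of $T$
or $T'$ can be recorded as a coloring of $S$ or $S'$ that is constant on the
trees, and then transferred. So $\T'\sim\T$, and $\bS$ encodes $\T$.

\begin{lemma}\label{balanced}
There is a $\theta>0$ such that every set $U\subset V(S)$ meets at least
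$(1+\theta)|U|$ edges of $S$.
\end{lemma}
\proof
Let the paths have length at most $l_0$, and put $\theta=1/(5l_0)$. On a path
of length $l$, each edge can be divided between its two ends so that every
inner vertex receives $1+\theta$, and each end of the path receives
$\frac12(1-(l-1)\theta)\geq\frac25$. A vertex of degree three receives at
least $\frac65\geq1+\theta$ in total. \qed

\subsection{Making the graphs regular}

We attach $S$ to a larger graph in such a way that it can be recognized by its
number of edges. Apply Proposition \ref{rrg} with $\eta=\theta/4$, and fix an
integer $b\geq\max(4/\theta,2/h)$. Let $W_0$ be the graph of order $K|S|$
given there, where $K\geq2/\gamma$ is a large constant. Let $m\to\infty$ so
slowly that $d^m\leq|S|$ and both $S$ and $W_0$ have girth at least $m$.

Give each vertex of $S$ free half-edges to bring its degree to $d$. Their
number is even, so we can pair them up. We treat the pairs one at a time. For
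a pair at the vertices $y,y'$, choose an edge $ww'$ of $W_0$ that is at
distance more than $2b$ in $W_0$ from all edges chosen before, and at distance
at least $m$ from $y$ and $y'$ in the current graph. This is possible if $K$
is large. Replace $ww'$ by $yw$ and $y'w'$, and call $w$ and $w'$
{\it terminals}. The girth stays at least $m$.

Let $G$ be the final graph, and let $W$ be what remains of $W_0$. Then $G$ is
$d$-regular, it contains $S$ as an induced subgraph, and $|G|=\Theta(|X|)$.

Terminals are at distance more than $2b$ from each other in $W$. Write $t(B)$
for the number of terminals in $B\subset V(W)$, and $e(B)$ for the number of
edges spanned by a set $B$. Suppose that $B$ is connected in $W$. If
$|B|\leq b$, then $B$ spans a tree and $t(B)\leq1$. If $|B|>b$, then
$t(B)\leq|B|/b$. Summing over components, we get two consequences. First,
\begin{equation}\label{sparse}
e(B)+t(B)\leq(1+\theta/2)|B|\qquad
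\text{for all }B\subset V(W)\text{ with }|B|\leq2|S|.
\end{equation}
Second, $W$ has edge expansion at least $\min(1,h/2)$.

It follows that the graphs $G$ are expanders. Indeed, let $A\subset V(G)$.
Passing to the complement, assume that $A$ contains at most half of $W$. Every
vertex of $G$ is within distance two of $W$. So every vertex of $A$ is within
distance two of $A\cap W$ or of an edge leaving $A$. Hence $|A|$ is at most a
constant times the number of edges leaving $A$.

\begin{lemma}\label{unique}
If $A\subset V(G)$ has $|A|=|S|+o(|S|)$ and $e(A)=e(S)+o(|S|)$, then
$|A\,\triangle\,V(S)|=o(|S|)$.
\end{lemma}
\proof
Put $U=V(S)\setminus A$ and $B=A\cap V(W)$, so that $|B|=|U|+o(|S|)$. By
Lemma \ref{balanced} and (\ref{sparse}),
$$e(A)\leq e(S)-(1+\theta)|U|+(1+\theta/2)|B|.$$
Therefore $|U|=o(|S|)$. \qed

\noindent
{\it Proof of Theorem \ref{enc} and of} (R).
Let $\bH\sim\G$ along a subsequence. The graphs $H$ have only $o(|H|)$ loops
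and multiple edges, which we discard. Transfer the indicator of $V(S)$ to $H$,
and let $S'$ be the subgraph induced on the resulting set. Then
$|S'|/|S|=(1+o(1))|H|/|G|$.

Any other subset of $H$ with asymptotically the same numbers of vertices and
edges differs from $S'$ in $o(|H|)$ vertices. To see this, transfer the two
sets together to $G$ and apply Lemma \ref{unique}.

Now extend a coloring of $S$ to $G$ by one new color, and transfer it to $H$.
By the previous paragraph the old colors occupy $S'$, up to $o(|H|)$ vertices.
So we get a coloring of $S'$ with asymptotically the same statistics.
Lemma \ref{unique} gives the same in the other direction. Thus $\bS'\sim\bS$,
and $\G$ encodes $\bS$. By transitivity $\G$ encodes $\X$.

Finally, the graph $T'$ read from $S'$ is a minor of $H$, and $|T'|/|H|$ is
bounded below by a constant that depends only on $\G$. Hence (R) follows from
Proposition \ref{decode}. \qed

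\begin{thebibliography}{99}

\bibitem{AT} V. Alekseev and A. Thom, On non-isomorphic universal sofic
groups, arXiv:2406.06741.

\bibitem{BG} E. Bachmat and E. Z. Goren, On the non ordinary locus in
Hilbert--Blumenthal surfaces, {\it Math. Ann.} {\bf 313} (1999).

\bibitem{BSz} \'A. Backhausz and B. Szegedy, On large-girth regular graphs and
random processes on trees, {\it Random Structures Algorithms} {\bf 53} (2018).

\bibitem{Ba} H. Bass, $K$-theory and stable algebra, {\it Publ. Math. IH\'ES}
{\bf 22} (1964).

\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence
subgroup problem for $\SL_n$ $(n\geq3)$ and $\mathrm{Sp}_{2n}$ $(n\geq2)$,
{\it Publ. Math. IH\'ES} {\bf 33} (1967).

\bibitem{BC} O. Becker and M. Chapman, Stability of approximate group actions:
uniform and probabilistic, {\it J. Eur. Math. Soc.} {\bf 25} (2023).

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, {\it Kazhdan's Property
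(T)}, Cambridge University Press, 2008.

\bibitem{BGS} M. Bellare, O. Goldreich and M. Sudan, Free bits, PCPs, and
nonapproximability: towards tight results, {\it SIAM J. Comput.} {\bf 27}
(1998).

\bibitem{Bo} B. Bollob\'as, {\it Random Graphs}, second edition, Cambridge
University Press, 2001.

\bibitem{BR} B. Bollob\'as and O. Riordan, Sparse graphs: metrics and random
models, {\it Random Structures Algorithms} {\bf 39} (2011).

\bibitem{Bow} L. Bowen, Periodicity and circle packings of the hyperbolic
plane, {\it Geom. Dedicata} {\bf 102} (2003).

\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, The
Aldous--Lyons conjecture I, arXiv:2408.00110; L. Bowen, M. Chapman and
T. Vidick, The Aldous--Lyons conjecture II, arXiv:2501.00173.

\bibitem{DELLM} I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes, Good
locally testable codes, arXiv:2207.11929.

\bibitem{E} G. Elek, On the limit of large girth graph sequences,
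{\it Combinatorica} {\bf 30} (2010).

\bibitem{EL} G. Elek and G. Lippner, An analogue of the Szemer\'edi Regularity
Lemma for bounded degree graphs, arXiv preprint, 2008.

\bibitem{HLS} H. Hatami, L. Lov\'asz and B. Szegedy, Limits of
locally-globally convergent graph sequences, {\it Geom. Funct. Anal.} {\bf 24}
(2014).

\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson, Expander graphs and their
applications, {\it Bull. Amer. Math. Soc.} {\bf 43} (2006).

\bibitem{Ko} R. Kottwitz, Points on some Shimura varieties over finite fields,
{\it J. Amer. Math. Soc.} {\bf 5} (1992).

\bibitem{KR} S. Kudla and M. Rapoport, Arithmetic Hirzebruch--Zagier cycles,
{\it J. Reine Angew. Math.} {\bf 515} (1999).

\bibitem{KT} G. Kun and A. Thom, Inapproximability of actions and Kazhdan's
property (T), arXiv:1901.03963.

\bibitem{RS} U. Rehmann and C. Soul\'e, Finitely presented groups of matrices,
in {\it Algebraic $K$-theory}, Lecture Notes in Math. {\bf 551}, Springer,
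1976.

\bibitem{St} H. Stamm, On the reduction of the Hilbert--Blumenthal-moduli
scheme with $\Gamma_0(p)$-level structure, {\it Forum Math.} {\bf 9} (1997).

\bibitem{Ta} R. M. Tanner, A recursive approach to low complexity codes,
{\it IEEE Trans. Inform. Theory} {\bf 27} (1981).

\bibitem{TX} Y. Tian and L. Xiao, On Goren--Oort stratification for
quaternionic Shimura varieties, {\it Compos. Math.} {\bf 152} (2016); Tate
cycles on some quaternionic Shimura varieties mod $p$, {\it Duke Math. J.}
{\bf 168} (2019).

\bibitem{TVZ} M. A. Tsfasman, S. G. Vl\u{a}du\c{t} and Th. Zink, Modular
curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound,
{\it Math. Nachr.} {\bf 109} (1982).

\end{thebibliography}

\end{document}
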